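\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Effective equidistribution of joinings of horocycle flows]
{Effective equidistribution of joinings of horocycle flows on
arbitrary compact hyperbolic surfaces}
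\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective form of Ratner's joining theorem for the horocycle
flows of two compact hyperbolic surfaces, without assuming arithmeticity.
If the surfaces are not commensurable, all orbits of the product flow
equidistribute at a uniform rate. The rate is a power of the time $T$ when
the traces of the two lattices are algebraic, and it is
$\exp(-(\log T)^{1/(m+1)-o(1)})$ when they generate a field of transcendence
degree $m$. For commensurable non-arithmetic surfaces the only obstructions
are finitely many closed orbits. As applications we obtain a gap for the
critical exponents of intersections of two lattices, and lower bounds on the
degree of the covers in the Ehrenpreis conjecture. The proof combines an
elementary scaling argument with a quantitative form of Margulis's
commensurator argument, made uniform over the algebraic specializations of
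the lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove rates of equidistribution for \emph{joinings of horocycle flows},
that is, for orbits of the product of the horocycle flows of two compact
hyperbolic surfaces. Such rates were known for arithmetic surfaces, and we
obtain them for all the others. We also derive two geometric consequences,
which measure how far non-commensurable surfaces are from having a common
cover.

To state the results, let $G=\SL(2,\R)$ and
\[
u_y=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad
a_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix}.
\]
Let $\Gamma_1,\Gamma_2<G$ be cocompact lattices and $M_i=\Gamma_i\backslash G$.
The group $G$ acts diagonally, on the right, on $M=M_1\times M_2$. Let
$\mathcal C$ be the set of $q\in G$ for which $\Gamma_1\cap q\Gamma_2q^{-1}$ is
a lattice. We call $\Gamma_1,\Gamma_2$ \emph{commensurable} if
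$\mathcal C\ne\emptyset$. Let $m$ be the transcendence degree over $\Q$ of the
field generated by the traces of the elements of $\Gamma_1$ and $\Gamma_2$. It
is always finite. Put
\[
\psi_0(t)=t,\qquad \psi_m(t)=\frac{t^{1/(m+1)}}{\log(e+t)}\quad(m\ge1).
\]
Volumes are normalized to be $1$, and $\|F\|$ denotes the sum of the supremum
norm and the Lipschitz constant of a function $F$.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma_1,\Gamma_2$ are not commensurable. There are $C,c>0$ such
that for all $x\in M$, all $T\ge1$ and all Lipschitz functions $F$ on $M$,
\[
\Bigl|\frac1T\int_0^TF(xu_y)\,dy-\int_MF\Bigr|
\le C\|F\|\,e^{-c\,\psi_m(\log T)} .
\]
In particular the error is at most $C\|F\|T^{-c}$ if all traces are algebraic.
\end{theorem}

For commensurable lattices $G$ has closed orbits in $M$. If the lattices are
not arithmetic there are finitely many. Let $\Y$ be their union and let
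$\delta(x)=\min\{1,\dist(x,\Y)\}$.

\begin{theorem}\label{thm:self}
Suppose that $\Gamma_1,\Gamma_2$ are commensurable and not arithmetic. There
are $C,c>0$ such that for all $x\in M\setminus\Y$, all $t\ge\log(1/\delta(x))$
and all Lipschitz functions $F$ on $M$,
\[
\Bigl|\int_0^1F(xu_ya_t)\,dy-\int_MF\Bigr|
\le C\|F\|\,e^{-c\,\psi_m(t+\log\delta(x))} .
\]
\end{theorem}

The restriction on $t$ is necessary, since the arc stays close to $\Y$ as long
as $e^t\delta(x)$ is small. Bounds on ergodic averages follow from the identity
\begin{equation}\label{eq:birkhoff}
\frac1T\int_0^TF(xu_y)\,dy=\int_0^1F(xa_{-t}u_ya_t)\,dy,\qquad T=e^t .
\end{equation}
In the algebraic case we can allow any number of factors.

\begin{theorem}\label{thm:multi}
Let $\Gamma_1,\dots,\Gamma_k$ be pairwise non-commensurable cocompact lattices
with algebraic traces. Then the estimate of Theorem~\ref{thm:main} holds on
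$M_1\times\dots\times M_k$ with error $C\|F\|T^{-c}$.
\end{theorem}

Polynomial equidistribution of a single horocycle flow is due to Burger
\cite{Bur}, with precise asymptotics by Flaminio and Forni \cite{FF}. Its
product with a rotation was treated by Venkatesh \cite{V}, by Tanis and Vishe
\cite{TV}, and by Flaminio, Forni and Tanis \cite{FFT}. None of these results
needs arithmeticity. Motivated by the work of Sarnak and Ubis \cite{SU} on
prime times, the authors of \cite{FFT} proposed joinings as a further target
for scaling methods.

Joinings were classified by Ratner \cite{Ra1}, and Theorem~\ref{thm:main}
without a rate follows from her work \cite{Ra1,Ra2}. Lindenstrauss, Mohammadi
and Wang \cite{LMW} proved a polynomial rate for \emph{arithmetic} lattices in
$G\times G$, by means of a projection theorem. Lindenstrauss, Mohammadi and
Yang \cite{LMY} have outlined an extension to arithmetic quotients with more
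factors. For lattices with algebraic entries, \cite[Theorem~1.3]{LMW} gives
equidistribution unless the initial point is close to a point with Zariski
dense stabilizer. That stabilizer need not be a lattice, so this alternative
can occur even when there are no closed orbits. For lattices with a
transcendental trace, which form the complement of a countable set in
Teichm\"uller space, we know of no earlier rate. The only pairs not covered by
Theorems~\ref{thm:main} and~\ref{thm:self} are the commensurable arithmetic
ones, and these are covered by \cite{LMW}.

\smallskip
Our closing argument has the following consequences.

\begin{corollary}\label{cor:geom}
\leavevmode
\begin{enumerate}
\item Suppose that $\Gamma_1,\Gamma_2$ are not both arithmetic. There is $c>0$
such that, for every $q\in G$, the group $\Gamma_1\cap q\Gamma_2q^{-1}$ is
either a lattice or has critical exponent at most $1-c$.
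\item Let $S_1,S_2$ be closed orientable hyperbolic surfaces with no common
finite cover. There is $C>0$ such that, if they have
$(1+\epsilon)$-bi-Lipschitz covers of degree at most $Q$, where $Q\ge2$, then
$\epsilon\ge\exp(-C(\log Q)^{m+1})$.
\end{enumerate}
\end{corollary}

Solan \cite{So} proved the analogue of (1) for intersections of a
geometrically finite Kleinian group with conjugates of $\SL(2,\R)$. Covers as
in (2) exist for every $\epsilon>0$ by the theorem of Kahn and Markovic
\cite{KM}. Luo \cite{Lu} has bounded their degree from above, and proved a
polynomial lower bound for arithmetic surfaces with the same invariant trace
field. Part (2) gives a polynomial lower bound whenever the traces are
algebraic.

We do not prove a polynomial rate when $m\ge1$. The exponent $1/(m+1)$ comes
from the arithmetic Nullstellensatz, and we do not know how to avoid it. We
also do not treat surfaces with cusps, and we make no claim on equidistribution
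at prime or polynomial times.

\smallskip
We end with an outline of the proof. The first half is a scaling argument that
works for all lattices. Nearby horocycle arcs in $M_2$ differ, after expansion,
by a slowly varying shift along the flow. This is Ratner's shearing. By mixing,
such arcs carry almost orthogonal functions, so few of them can correlate with
a given arc in $M_1$. This use of the Cauchy--Schwarz inequality follows
\cite{V}. Since a badly distributed arc has many badly distributed sub-arcs,
the estimate can be iterated over scales. It shows that the exceptional arcs
form a set of very small dimension. No projection theorem is needed.

The second half is a closing lemma, as in \cite{LMW}. An exceptional orbit
produces many approximate relations $\gamma_1^{-1}q\gamma_2\approx q'$. The
Nullstellensatz makes them exact in an algebraic specialization of the two
lattices; Breuillard \cite{Br2} used it similarly for free subgroups. At a
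suitable place of the specialization, the matrix that replaces $q$ grows along
most geodesics, which bounds the number of relations. We prove this growth by
boundary maps, as in Margulis's commensurator theorem \cite{Ma}, and exploit it
through a Margulis function \cite{EM}. The main difficulty is that the
specialization changes with the scale. We obtain uniformity from degenerations
in the manner of Morgan and Shalen \cite{MS}. The place is selected by means of
an almost law, an idea taken from the proof by Chen, Hurtado and Lee \cite{CHL}
of Breuillard's height gap theorem \cite{Br1}.

\section{Statement of results}

We fix a left-invariant Riemannian metric on $G$ and use the induced metrics on
quotients and products. Vectors and matrices carry the maximum norm. For
$h\in G$ let $|h|$ be the distance from $i$ to $hi$ in the hyperbolic plane
$\HH$. Right translation by $h$ is $O(e^{|h|})$-Lipschitz. Implied constants
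may depend on the lattices.

\subsection{Expanding arcs}
Let $\A_tF(x)=\int_0^1F(xu_ya_t)\,dy$. Since
$u_ya_su_{y'}=u_{y+e^{-s}y'}a_s$, we have
\begin{equation}\label{eq:semigroup}
|\A_tF-\A_s\A_{t-s}F|\le2e^{-s}\sup|F|\qquad(0\le s\le t).
\end{equation}
Consequently, if $\sup|F|\le1$, $|\A_tF(x)|\ge\eta$ and $e^{-s}\le\eta/8$, then
\begin{equation}\label{eq:descend}
\Leb\{y\in[0,1]:|\A_{t-s}F(xu_ya_s)|\ge\eta/2\}\ge\eta/4 .
\end{equation}

Write $h\cdot y$ for the M\"obius action. For $h$ close to $1$ and $|y|\le1$,
the matrix $u_{-h\cdot y}hu_y$ is lower triangular. Hence, for $t\ge0$,
\begin{equation}\label{eq:bruhat}
hu_ya_t=u_{h\cdot y}\,a_t\,b,\qquad \dist(b,1)\ll\dist(h,1).
\end{equation}
A change of variable then gives, uniformly in $t\ge0$,
\begin{equation}\label{eq:lip}
|\A_tF(xh)-\A_tF(x)|\ll\|F\|\dist(h,1).
\end{equation}
For $w=\left(\begin{smallmatrix}\beta&\alpha\\ \zeta&-\beta\end{smallmatrix}\right)$
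put $P_w(y)=\alpha+2\beta y-\zeta y^2$. The upper right entry of
$\Ad(u_ya_t)^{-1}w$ is $e^tP_w(y)$, and
$\exp(w)\cdot y=y+P_w(y)+O(|w|^2)$ for $w$ small. For $w\ne0$,
\begin{equation}\label{eq:sublevel}
\Leb\{y\in[-1,1]:|P_w(y)|\le\epsilon|w|\}\ll\epsilon^{1/2}.
\end{equation}

We use two classical estimates on a single compact quotient. There is
$\kappa\in(0,1/4]$ such that, for Lipschitz functions $f$,
\begin{align}
\Bigl|\A_tf(x)-\int f\Bigr|&\ll e^{-\kappa t}\|f\|,\label{eq:E}\\
\Bigl|\int f(xu_\tau)\overline{f(x)}\,dx\Bigr|&\ll(1+|\tau|)^{-\kappa}\|f\|^2
\qquad\text{if }\int f=0.\label{eq:M}
\end{align}
For smooth functions see \cite{Bur,FF,Ra3}. The Lipschitz case follows by
smoothing.

Our first technical theorem says that few arcs are badly distributed.

\begin{theorem}\label{thm:few}
Let $M_1,\dots,M_k$ be compact quotients of $G$ and
$M'=M_2\times\dots\times M_k$. Assume that \eqref{eq:E} holds on $M'$, as it
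does when $k=2$. There is $C>0$ with the following property. Let
$F=f_1\otimes\dots\otimes f_k$, where $\|f_i\|\le1$ and $\int f_i=0$. For
$t\ge e$, $\log t\le L\le t$ and $x_1\in M_1$, the set
\[
\{z\in M':|\A_tF(x_1,z)|\ge e^{-L}\}
\]
is covered by $\exp\bigl(CL\log(et/L)\bigr)$ balls of radius $e^{-t}$.
\end{theorem}

\subsection{Closed orbits and approximate relations}
From now on, statements about the pair $\Gamma_1,\Gamma_2$ assume that
\emph{it is not a commensurable pair of arithmetic lattices}.

By Ratner's theorem \cite{Ra2}, every $G$-orbit in $M$ is closed or dense. The
orbit of $(\Gamma_1g_1,\Gamma_2g_2)$ is closed exactly when
$g_1g_2^{-1}\in\mathcal C$. If $\mathcal C\neq\emptyset$, it is a coset of the
commensurator of $\Gamma_1$, which contains $\Gamma_1$ with finite index by
Margulis's theorem \cite[Chapter~IX]{Ma}. So the union $\Y$ of the closed
orbits is a compact submanifold, transverse to the fibres of $M\to M_1$. We put
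$\delta=1$ if $\Y=\emptyset$, and we lift $\delta$ to $G\times G$. For $g_1,g_2$
in a compact set,
$\delta(g_1,g_2)\asymp\min\{1,\dist(g_1g_2^{-1},\mathcal C)\}$.

Write $x[w]=(x_1,x_2\exp w)$, so that $x[w]h=(xh)[\Ad(h)^{-1}w]$. A point near
$\Y$ has the form $z[w]$ with $z\in\Y$ and $w$ small, and
$\delta(z[w])\asymp|w|$ for all such $z$ and all small $w$. Also
$\delta(xh)\gg e^{-|h|}\delta(x)$ for all $x$ and $h$.

The second technical theorem is the closing lemma.

\begin{theorem}\label{thm:count}
For every compact $\Omega\subset G$ there are $A,c_0,s_0>0$ such that the
following holds. Let $s\ge s_0$ and $q,q'\in\Omega$, with
$\dist(q,\mathcal C)\ge e^{-s}$. Then the set
\[
\mathcal S=\bigl\{(\gamma_1,\gamma_2)\in\Gamma_1\times\Gamma_2:\
|\gamma_1|\le s,\ \ \|\gamma_1^{-1}q\gamma_2-q'\|\le e^{-As^{m+1}}\bigr\}
\]
has at most $e^{(1-c_0)s}$ elements.
\end{theorem}

The trivial bound is $O(e^s)$, and it is attained in order of magnitude when
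$q=q'$ is a fixed element of $\mathcal C$.

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:self} and~\ref{thm:multi}]
By \eqref{eq:birkhoff} it suffices to estimate $\A_tF$, and we may assume that
$t$ is large. In Theorem~\ref{thm:multi} we have $m=0$, we put $\delta=1$, and
we argue by induction on $k$. Thus \eqref{eq:E} holds on $M'$ in all cases.

Suppose $\|F\|\le1$. A partition of unity writes $F$, up to an error
$O(\epsilon)$, as a sum of $O(\epsilon^{-3k})$ products of functions of norm
$O(1/\epsilon)$. We may take $\epsilon$ to be a small power of the error term,
so it is enough to treat products. Subtracting the means of the factors
produces terms with fewer factors, which are covered by \eqref{eq:E} or by
induction. So let $F$ be as in Theorem~\ref{thm:few}.

Take $A\ge1$ and $c_0$ from Theorem~\ref{thm:count}, for a sufficiently large
$\Omega$, and put $s=s(t)=(t/4A)^{1/(m+1)}$. We claim that for some $c>0$ and
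all large $t$,
\begin{equation}\label{eq:claim}
\delta(x)\ge e^{-s(t)/2}\quad\Longrightarrow\quad
|\A_tF(x)|<\eta:=e^{-L},\qquad L=c\,\psi_m(t).
\end{equation}
Note that $L\log(et/L)$ is an arbitrarily small multiple of $s$ when $c$ is
small and $t$ is large. This holds both for $m=0$ and for $m\ge1$.

Suppose that $|\A_tF(x)|\ge\eta$, and consider the set of $y$ given by
\eqref{eq:descend}. Cover $M_1$ by $O(\eta^{-3})$ balls whose radius is a small
multiple of $\eta$. Retain those $y$ for which $x_1u_ya_s$ lies in the most
popular ball, and let $z_1$ be its centre. For these $y$, by \eqref{eq:lip},
there is a small $h_y\in G$ such that $xu_ya_sh_y$ has first coordinate $z_1$
and $|\A_{t-s}F(xu_ya_sh_y)|\ge\eta/4$. Now apply Theorem~\ref{thm:few} and the
pigeonhole principle. If $c$ is small, we obtain a set $E\subset[0,1]$ with
\begin{equation}\label{eq:lowerE}
\Leb(E)\ge e^{-c_0s/2}
\end{equation}
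and a point $z_2\in M_2$ such that $x_2u_ya_sh_y$ is within $e^{-(t-s)}$ of
$z_2$ for all $y\in E$.

Choose representatives $g_i$ of $x_i$ and $g_i'$ of $z_i$ in a fixed compact
set, for $i=1,2$. For $y\in E$ there are $\gamma_i\in\Gamma_i$ with
\[
g_1u_ya_sh_y=\gamma_1g_1',\qquad g_2u_ya_sh_y=\gamma_2g_2'\exp w,\qquad
|w|\ll e^{-t/2}.
\]
Put $q=g_1g_2^{-1}$ and $q'=g_1'g_2'^{-1}$. Then
$\gamma_1^{-1}q\gamma_2=q'+O(e^{-t/2})$ and $|\gamma_1|\le s+O(1)$. Since
$t/2=2As^{m+1}$, Theorem~\ref{thm:count} applies with $s+O(1)$ in place of $s$.
So there are $O(e^{(1-c_0)s})$ possibilities for $\gamma_1$. Each accounts for
a set of $y$ of measure $O(e^{-s})$, because $y+ie^{-s}$ is at bounded distance
from $g_1^{-1}\gamma_1i$. Hence $\Leb(E)\ll e^{-c_0s}$, which contradicts
\eqref{eq:lowerE}. This proves \eqref{eq:claim}, and with it
Theorems~\ref{thm:main} and~\ref{thm:multi}.

For Theorem~\ref{thm:self}, let $t'=t+\log\delta(x)$, which we may assume
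large, and let $s'=s(t')$. If $\delta(x)\ge e^{-s'/2}$, then \eqref{eq:claim}
applies directly. Otherwise write $x=z[w]$ with $z\in\Y$, and let
$t_1=\log(1/\delta(x))-C_0$ with $C_0$ a large constant. Then
$\delta(xu_ya_{t_1})\gg|P_w(y)|/|w|$. By \eqref{eq:sublevel}, this is at least
$e^{-s'/2}$ outside a set of $y$ of measure $O(e^{-s'/4})$. We conclude by
using \eqref{eq:semigroup} with $t_1$ in place of $s$, and then
\eqref{eq:claim} at time $t-t_1\ge t'$.
\end{proof}

\section{Scaling of exceptional sets}

In this section we prove Theorem~\ref{thm:few}. Write $F=f_1\otimes f$, where
$f$ is a function on $M'$. For $w\in\mathfrak{sl}(2,\R)^{k-1}$ and
$\tau\in\R^{k-1}$, we define $\exp w$, $P_w$ and $u_\tau$ componentwise. Let
$\theta=\kappa/8$.

\subsection{Almost orthogonality}

\begin{lemma}\label{lem:orth}
Let $z\in M'$ and $t\ge0$, and put $\phi_w(y)=f(z\exp(w)u_ya_t)$. If
$|w|,|w'|\le e^{-(1-\theta)t}$, then
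\[
\Bigl|\int_0^1\phi_w\overline{\phi_{w'}}\,dy\Bigr|\ll(1+e^t|w-w'|)^{-\kappa}.
\]
\end{lemma}

\begin{proof}
We may assume that $t$ is large. Put $z_y=zu_ya_t$, $\tau=e^tP_w$ and
$\tau'=e^tP_{w'}$. By \eqref{eq:bruhat},
\[
\phi_w(y)=f(z_yu_{\tau(y)})+O(|w|+e^t|w|^2)
=f(z_yu_{\tau(y)})+O(e^{-(1-2\theta)t}),
\]
and likewise for $w'$. The polynomials $\tau,\tau'$ and their derivatives are
$O(e^{\theta t})$ on $[0,1]$. Divide $[0,1]$ into intervals of length
comparable to $e^{-t/2}$. On each of them we replace $\tau,\tau'$ by constants,
at a cost $O(e^{(\theta-1/2)t})$.

For constant $\tau,\tau'$, the function
$\Psi(z)=f(zu_\tau)\overline{f(zu_{\tau'})}$ has norm $O(e^{2\theta t})$. The
average of $\Psi(z_y)$ over one of our intervals is a value of
$\A_{t/2+O(1)}\Psi$. By \eqref{eq:E} it equals
$\int\Psi+O(e^{(2\theta-\kappa/2)t})$. By \eqref{eq:M}, applied in each factor,
$|\int\Psi|\ll(1+|\tau-\tau'|)^{-\kappa}$. Altogether the integral is
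\[
\ll\int_0^1\bigl(1+e^t|P_{w-w'}(y)|\bigr)^{-\kappa}dy+e^{-\theta t}.
\]
The first term has the required size by \eqref{eq:sublevel}, as $\kappa<1/2$.
So does the second, as $e^t|w-w'|\le2e^{\theta t}$.
\end{proof}

Let $\mathcal N(E,r)$ be the least number of balls of radius $r$ that cover
$E\subset M'$. Changing $r$ by a bounded factor changes it by a bounded factor.
For $0<\eta\le1/2$ put
\[
\mathcal B_t(\eta;x_1)=\{z\in M':|\A_tF(x_1,z)|\ge\eta\},\qquad
n_t(\eta)=\sup_{x_1\in M_1}\mathcal N\bigl(\mathcal B_t(\eta;x_1),e^{-t}\bigr).
\]

\begin{lemma}\label{lem:bessel}
For $\mathcal B=\mathcal B_t(\eta;x_1)$ we have
$\mathcal N(\mathcal B,e^{-t})\le\eta^{-C}\mathcal N(\mathcal B,e^{-(1-\theta)t})$.
\end{lemma}

\begin{proof}
Fix $z\in M'$. Let $w_1,\dots,w_J$ have norm at most $e^{-(1-\theta)t}$ and
satisfy $z\exp w_j\in\mathcal B$. Suppose that they are
$C_1\eta^{-2/\kappa}e^{-t}$-separated. If $C_1$ is large, Lemma~\ref{lem:orth}
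shows that the inner products of distinct $\phi_{w_j}$ are at most $\eta^2/2$.
For suitable complex numbers $\epsilon_j$ of modulus $1$,
\[
J\eta\le\Bigl|\int_0^1f_1(x_1u_ya_t)\sum_j\epsilon_j\phi_{w_j}(y)\,dy\Bigr|
\le\bigl(J+J^2\eta^2/2\bigr)^{1/2}.
\]
Hence $J\le2\eta^{-2}$. So the part of $\mathcal B$ in any ball of radius
$e^{-(1-\theta)t}$ is covered by $O(\eta^{-2})$ balls of radius
$O(\eta^{-2/\kappa}e^{-t})$. Each of these is covered by $\eta^{-O(1)}$ balls
of radius $e^{-t}$.
\end{proof}

\subsection{The iteration}

\begin{lemma}\label{lem:step}
If $e^{-\theta t/2}\le\eta/8$, then
$n_t(\eta)\le\eta^{-C}\,n_{(1-\theta/2)t}(\eta/2)$.
\end{lemma}

\begin{proof}
Let $s=\theta t/2$, and let $z_1,\dots,z_J\in\mathcal B_t(\eta;x_1)$ be
$e^{-(1-\theta)t}$-separated. By \eqref{eq:descend} and averaging, there is
$y\in[0,1]$ such that at least $J\eta/4$ of the points $z_ju_ya_s$ lie in
$\mathcal B_{t-s}(\eta/2;x_1u_ya_s)$. The mutual distances of these points are
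$\gg e^{-(1-\theta)t-s}=e^{-(t-s)}$. Thus $J\eta\ll n_{t-s}(\eta/2)$, and
Lemma~\ref{lem:bessel} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Let $t_j=(1-\theta/2)^jt$ and $\eta_j=2^{-j}e^{-L}$. Let $J$ be the first index
with $t_J\le DL$, where $D\ge1$ is a constant to be chosen. Then
$J\ll\log(et/L)\ll L$. So $\log(8/\eta_j)\le C_1L$ for $j\le J$, with $C_1$
independent of $D$. Take $D=2C_1/\theta$. Lemma~\ref{lem:step} then applies to
$(t_j,\eta_j)$ for every $j<J$, and trivially
$n_{t_J}(\eta_J)\ll e^{3kDL}$. Hence $\log n_t(e^{-L})\ll(J+1)L$.
\end{proof}

\section{Growth of intertwining matrices}\label{sec:growth}

In this section $\F$ is either a complete non-archimedean valued field, or $\C$
with the absolute value $|\cdot|^\alpha$ for some $\alpha\in(0,1]$. We do not
assume that $\F$ is locally compact. The distance between two lines in $\F^2$
is measured by $|\det(v,v')|$, where $v,v'$ are generators of norm $1$.

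Let $\Gamma<G$ be a cocompact lattice and $\rho:\Gamma\to\SL(2,\F)$ a
representation. We call $\rho$ \emph{non-degenerate} if
$\tr\rho([a^2,b^2])\ne2$ for some $a,b\in\Gamma$. In that case $\rho$ is
absolutely irreducible and preserves no pair of lines, and it is bounded
exactly when its traces are bounded. We call $\rho$ \emph{standard} if $\F=\C$
and $\rho(\gamma)=\pm T\gamma T^{-1}$ for a fixed matrix $T$.

Fix relatively compact Borel fundamental domains $\mathcal F_i\subset G$ for
$\Gamma_i$. Define $[g_i]\in\Gamma_i$ by $g_i\in[g_i]\mathcal F_i$. Given
representations $\rho_i$ of $\Gamma_i$ and a non-zero $2\times2$ matrix $B$ over
$\F$, put
\[
B^\gamma=\rho_1(\gamma_1)^{-1}B\rho_2(\gamma_2),\qquad
N_B(g)=\|B^{([g_1],[g_2])}\|
\]
for $\gamma\in\Gamma_1\times\Gamma_2$ and $g\in G\times G$. Then
\begin{equation}\label{eq:equiv}
N_B(\gamma g)=N_{B^\gamma}(g).
\end{equation}

\begin{proposition}\label{prop:growth}
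Suppose that $\rho_1,\rho_2$ are non-degenerate, not both bounded and not both
standard. There is $\lambda>0$ such that, given $\epsilon,\delta_1>0$, the
following holds for all large $r$. For every $B\ne0$ and every $g$ with
$\delta(g)\ge\delta_1$,
\[
\Leb\{y\in[-1,1]:N_B(gu_ya_r)<e^{\lambda r}N_B(g)\}\le\epsilon .
\]
\end{proposition}

We shall use the averages $I_r\Phi(g)=\frac12\int_{-1}^1\Phi(gu_ya_r)\,dy$. If
$y,y'$ are independent and uniform on $[-1,1]$ and $s\ge0$, the density of
$y+e^{-s}y'$ is at least $1/4$ on $[-1,1]$. So for $\Phi\ge0$,
\begin{equation}\label{eq:submult}
I_{s+r}\Phi\le2I_sI_r\Phi .
\end{equation}
The following standard inequality is proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:delta}
For all $r\ge0$ we have
$I_r(\delta^{-1/3})\ll e^{-r/4}\delta^{-1/3}+1$ outside $\Y$.
\end{lemma}

\subsection{Boundary maps}
For $p\in\partial\HH$ choose measurably $\gamma_r(p)\in\Gamma$ such that
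$\gamma_r(p)i$ is at bounded distance from the point at time $r$ on the
geodesic ray from $i$ to $p$.

\begin{lemma}\label{lem:boundary}
Let $\rho$ be non-degenerate and unbounded. There are $\lambda>0$ and a
measurable equivariant map $\xi:\partial\HH\to\mathbb P^1(\F)$ with the
following properties. For almost every $p$ we have
$\|\rho(\gamma_r(p))\|\ge e^{2\lambda r}$ for large $r$, and the line spanned
by the largest column of $\rho(\gamma_r(p))$ tends to $\xi(p)$. Moreover
$\xi(p)\ne\xi(p')$ for almost every pair $(p,p')$.
\end{lemma}

\begin{proof}
The group $\SL(2,\F)$ acts on hyperbolic $3$-space or on the real tree of $\F$.
The displacement of the base point by a matrix $A$ is a constant multiple of
$\log\|A\|$, up to a bounded error. In the tree we restrict to the convex hull
of a $\Gamma$-orbit, which is separable. Since the traces are unbounded,
$\rho(\Gamma)$ contains a loxodromic element. A finite invariant set of lines
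would consist of eigenlines of this element, so there is none. Hence some
conjugate of the element has two different eigenlines, and the action is
non-elementary. It remains so on a torsion-free subgroup of finite index.

On that subgroup take the Lyons--Sullivan random walk $Z_n$ \cite{LS,Ka1}. Its
steps have full support and finite first moment, and $Z_ni$ converges to a
point $p\in\partial\HH$ whose law is in the Lebesgue class. By sublinear
tracking \cite{Ka2}, there is $\ell>0$ such that $Z_n^{-1}\gamma_{\ell n}(p)$
has word length $o(n)$ almost surely. By \cite[Theorem~1.2]{MT}, a
non-elementary random walk on a separable geodesic hyperbolic space has
positive drift; see also \cite{DF}. Thus $\liminf n^{-1}\log\|\rho(Z_n)\|$ is
at least a positive constant. This gives the first assertion.

If $A\in\SL(2,\F)$ and $D$ ranges over a finite subset of $\SL(2,\F)$, the
determinant of a column of $A$ and a column of $AD$ is bounded. So the largest
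columns of $A$ and $AD$ span lines at distance $O(\|A\|^{-2})$. It follows that
our lines form a Cauchy sequence. Its limit $\xi(p)$ does not depend on the
choice of $\gamma_r(p)$, and is equivariant.

Finally, $\Gamma$ acts ergodically on $\partial\HH\times\partial\HH$. If
$\xi(p)=\xi(p')$ on a set of positive measure, then $\xi$ is essentially
constant, and its value is an invariant line. This is impossible.
\end{proof}

The map $\xi$ takes its values in a separable subset of $\mathbb P^1(\F)$. By
Lusin's theorem, $h\mapsto\xi\circ h$ is therefore continuous on $G$ for
convergence in measure.

Suppose now that both $\rho_1$ and $\rho_2$ are unbounded, with boundary maps
$\xi_1,\xi_2$. Let $v_i(p)$ be a generator of $\xi_i(p)$ of norm $1$. For
$g\in G\times G$, consider the $4\times4$ determinant
\[
Q_g(y_1,\dots,y_4)=
\bigl|\det\bigl(v_1(g_1\cdot y_j)\otimes v_2(g_2\cdot y_j)\bigr)_{1\le j\le4}\bigr| .
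\]
It depends continuously on $g$, for convergence in measure on bounded sets.

\begin{lemma}\label{lem:rigid}
Under the hypotheses of Proposition~\ref{prop:growth}, if $\delta(g)>0$ then
$Q_g>0$ almost everywhere.
\end{lemma}

\begin{proof}
For almost every $(y_1,y_2,y_3)$, the three lines $\xi_i(g_i\cdot y_j)$ are
distinct for each $i$. There is then a unique $b\in\PGL(2,\F)$ such that
\begin{equation}\label{eq:match}
\xi_1(g_1\cdot y)=b\,\xi_2(g_2\cdot y)
\end{equation}
for $y=y_1,y_2,y_3$. The three corresponding tensors span the kernel of the
linear form $v\otimes v'\mapsto\det(v,bv')$. So $Q_g(y_1,y_2,y_3,y)=0$ exactly
when \eqref{eq:match} holds.

Let $Z$ be the set of $g$ for which $Q_g=0$ almost everywhere. Equivalently,
\eqref{eq:match} holds almost everywhere for some $b$. Thus $Z$ projects to a
closed $G$-invariant subset of $M$. We claim that this subset lies in $\Y$.

If not, Ratner's theorem gives $Z=G\times G$. Comparing $(h,1)$ with $(1,1)$,
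we find for each $h\in G$ a unique $b(h)\in\PGL(2,\F)$ with
$\xi_1\circ h=b(h)\xi_1$ almost everywhere. The map $b$ is a homomorphism, and
it extends the projectivization of $\rho_1$. It is continuous, because
$\xi_1\circ h$ is continuous in measure and a projective map depends
continuously on the images of three distinct points. Since $G$ is connected and
$b$ is non-trivial, $\F=\C$ and $b$ is conjugate to the inclusion. So $\rho_1$
is standard. By symmetry so is $\rho_2$, a contradiction. This proves the
claim.

Suppose that $Q_g=0$ on a set of positive measure. Then \eqref{eq:match} holds,
for some $b$, on a set $E\subset\R$ of positive measure. After replacing $g$ by
some $gu_{y_0}$ we may assume that $E\subset[-1,1]$. Let $y$ be a density point
of $E$. The relation \eqref{eq:match} holds for $gu_ya_r$ on the set
$e^r(E-y)$, which exhausts every bounded interval in measure as $r\to\infty$.
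The zero set of $Q_g$ is unchanged when $g$ is multiplied on the left by
$\Gamma_1\times\Gamma_2$. By continuity in measure, every limit point of
$gu_ya_r$ in $M$ comes from $Z$, and so lies in $\Y$. Therefore
$\delta(gu_ya_r)\to0$ for almost every $y\in E$. By Fatou's lemma this
contradicts Lemma~\ref{lem:delta}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:growth}}
By \eqref{eq:equiv} we may assume that $g\in\mathcal F_1\times\mathcal F_2$ and
$\|B\|=1$, so that $N_B(g)=1$. Let $A_i=\rho_i([g_iu_ya_r])$, and let $c_i$ be
its largest column, rescaled to have norm $1$. For basis vectors $e,e'$, the
number $\det(A_1e,BA_2e')=\det(e,A_1^{-1}BA_2e')$ is an entry of
$A_1^{-1}BA_2$, up to sign. Hence
\begin{equation}\label{eq:column}
N_B(gu_ya_r)\ge\|A_1\|\,\|A_2\|\,|\det(c_1,Bc_2)| .
\end{equation}
The elements $[g_iu_ya_r]$ and $\gamma_r(g_i\cdot y)$ differ on the right by an
element of a fixed finite set. Suppose that $\rho_i$ is unbounded. By
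Lemma~\ref{lem:boundary} and Egorov's theorem, $\|A_i\|\gg e^{2\lambda_ir}$ and
the line of $c_i$ tends to $\xi_i(g_i\cdot y)$, uniformly in $g$ and in $y$
outside a set of measure $\epsilon/4$ that depends on $g$.

Assume first that both representations are unbounded. By Lemma~\ref{lem:rigid},
continuity in measure and compactness, there is $\epsilon'>0$ such that
\[
\Leb\{(y_1,\dots,y_4)\in[-1,1]^4:Q_g\le\epsilon'\}\le(\epsilon/2)^4
\]
for all $g\in\mathcal F_1\times\mathcal F_2$ with $\delta(g)\ge\delta_1$. Let
$E$ be the set of $y\in[-1,1]$ with
$|\det(v_1(g_1\cdot y),Bv_2(g_2\cdot y))|\le\epsilon''$. By Cramer's rule,
$Q_g\ll\epsilon''$ on $E^4$. So $\Leb(E)\le\epsilon/2$ if $\epsilon''$ is small
in terms of $\epsilon'$, whatever $B$ is. Outside a set of measure $\epsilon$,
\eqref{eq:column} now gives
$N_B(gu_ya_r)\gg\epsilon''e^{2\lambda_1r}$. This exceeds $e^{\lambda_1r}$ for
large $r$.

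Assume next that $\rho_2$ is bounded, and let $v$ be the largest column of $B$.
Then
\[
N_B(gu_ya_r)\gg\|A_1^{-1}B\|\ge\|A_1\|\,|\det(c_1,v)| .
\]
Since $\xi_1(p)\ne\xi_1(p')$ almost everywhere, the measure of the set of $y$
with $|\det(v_1(g_1\cdot y),v)|\le\epsilon''$ tends to $0$ with $\epsilon''$,
uniformly in $g_1$ and $v$. We conclude as before. The case of bounded $\rho_1$
follows by replacing $B$ with its adjugate. \qed

\section{Specializations of the lattices}\label{sec:spec}

Let $\mathcal T$ be the ring generated by the traces of $\Gamma_1$ and
$\Gamma_2$. It is generated by the traces of a finite set $\Sigma$; see
\cite[Chapter~3]{MR} for this and for the trace identities below. In each
$\Gamma_i$ choose two squares $\alpha_i,\beta_i$ that generate a free group of
rank two, and put $\Delta_i=\tr[\alpha_i,\beta_i]-2\ne0$. Conjugate $\Gamma_i$
by a matrix $T_i\in\operatorname{GL}(2,\C)$ so that
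\[
\alpha_i=\begin{pmatrix}\mu&1\\0&\mu^{-1}\end{pmatrix},\qquad
\beta_i=\begin{pmatrix}\nu&0\\ \zeta&\nu^{-1}\end{pmatrix}.
\]
Let $\mathcal R\subset\C$ be the ring generated by the entries of the two
conjugated groups. It is finitely generated.

The entries displayed above are integral over $\mathcal T$. The trace form has
discriminant $-\Delta_i^2$ in the basis $1,\alpha_i,\beta_i,\alpha_i\beta_i$.
So for $\gamma\in\Gamma_i$, the matrix $\Delta_i^2\gamma$ is a
$\mathcal T$-linear combination of this basis, and
\begin{equation}\label{eq:integral}
\Delta_i^2\times(\text{any entry of }T_i\gamma T_i^{-1})
\text{ is integral over }\mathcal T .
\end{equation}
In particular $\mathcal R$ has transcendence degree $m$.

A \emph{specialization} is a ring homomorphism $\sigma$ from $\mathcal R$ to
$\C$, or to $\C_p$ for some prime $p$. It defines representations
$\rho_i^\sigma$ of $\Gamma_i$. We shall attach to certain specializations
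weights $R_\sigma>0$, with $R_\sigma\ge1$ in the complex case, such that
\begin{equation}\label{eq:weight}
\log|\sigma(f)|\le C_fR_\sigma\qquad(f\in\mathcal R),
\end{equation}
where $C_f$ does not depend on $\sigma$.

A sequence $\sigma_n$ of such specializations, with weights $R_n$, has a limit
along any non-principal ultrafilter $\mathcal U$. Consider the ring of
sequences $(z_n)$, with $z_n$ in the target field of $\sigma_n$, for which
$\lim_{\mathcal U}|z_n|^{1/R_n}$ is finite. Divide by the ideal on which this
limit vanishes, and let $\F$ be the completion of the resulting valued field.
If the $\sigma_n$ are complex and $R_n$ is bounded along $\mathcal U$, then
$\F=\C$. Otherwise $\F$ is non-archimedean. By \eqref{eq:weight} we obtain a
homomorphism $\mathcal R\to\F$, and hence \emph{limit representations}
$\rho_1,\rho_2$ over $\F$.

\begin{proposition}\label{prop:places}
Suppose that $\Gamma_1,\Gamma_2$ are not both arithmetic. There are a finitely
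generated ring $\mathcal R'\supset\mathcal R$ in the fraction field of
$\mathcal R$, and a family $\mathfrak S$ of specializations with weights
satisfying \eqref{eq:weight}, such that:
\begin{enumerate}
\item for every homomorphism $\mathcal R'\to\overline\Q$, some
$\sigma\in\mathfrak S$ has the same kernel in $\mathcal R$;
\item the limit representations of any sequence in $\mathfrak S$ satisfy the
hypotheses of Proposition~\ref{prop:growth}.
\end{enumerate}
\end{proposition}

\begin{proof}
Let first $m=0$, and say that $\Gamma_1$ is not arithmetic. By Takeuchi's
criterion \cite{Ta}, one of two things happens. Either some trace of $\Gamma_1$
is not an algebraic integer, or there is a complex embedding that moves some
$\tr^2\gamma$ and under which the traces of $\Gamma_1$ are unbounded. In both
cases there is an injective specialization $\sigma$ for which $\rho_1^\sigma$
is unbounded and not standard. Both $\rho_i^\sigma$ are non-degenerate. Every
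homomorphism $\mathcal R\to\overline\Q$ is injective, so we may take
$\mathcal R'=\mathcal R$, $\mathfrak S=\{\sigma\}$ and $R_\sigma=1$.

Let now $m\ge1$. By a theorem of Thom \cite{Th}, there is a non-trivial word
$W$ in two letters such that $|\tr W-2|\le1/256$ on
$\operatorname{SU}(2)\times\operatorname{SU}(2)$. The number
\[
\Theta_0=\Delta_1\Delta_2\,\bigl(\tr W(\alpha_1,\beta_1)-2\bigr)
\]
is non-zero, because $\Gamma_1$ has no non-trivial unipotent elements. If
$\Theta_0$ is transcendental, let $\Theta=\Theta_0$. Otherwise let
$\Theta=\Theta_0\tr^2\gamma$, where $\gamma$ has transcendental trace. Then
$\Theta\in\mathcal T$ is transcendental. For a complex specialization $\sigma$
with non-degenerate $\rho_i^\sigma$, it has two properties:
\begin{itemize}
\item if both $\rho_i^\sigma$ are bounded, then $|\sigma(\Theta)|\le1/4$, since
they are conjugate into $\operatorname{SU}(2)$;
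\item if both are standard, then $\sigma(\Theta)=\Theta$, since
$\alpha_i,\beta_i$ are squares.
\end{itemize}

Let $D=\{|z|\le1/2\}\cup\{|z-\Theta|\le\epsilon\}\subset\C$. If $j$ is large
and then $\epsilon$ is small, we have $|z^j(z-\Theta)|\le1/2$ on $D$. So $D$
has transfinite diameter less than $1$. By Fekete's theorem \cite{Fe}, only
finitely many algebraic integers have all their conjugates in $D$. Let
$P\in\Z[z]$ be a non-zero polynomial vanishing at all of them. Then
$P(\Theta)\ne0$, and we put $\mathcal R'=\mathcal R[1/P(\Theta)]$.

Let $\mathfrak S$ consist of the $p$-adic specializations with
$|\sigma(\Theta)|>1$ and the complex specializations with
$\sigma(\Theta)\notin D$. Under a homomorphism $\mathcal R'\to\overline\Q$, the
image of $\Theta$ is not a root of $P$. So it is non-integral or has a
conjugate outside $D$. Composing with a suitable embedding of $\overline\Q$
proves (1).

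For $\sigma\in\mathfrak S$ let
$H_\sigma=\max_{\gamma\in\Sigma}|\sigma(\tr\gamma)|$. In the $p$-adic case
$H_\sigma>1$, and we put $R_\sigma=\log H_\sigma$. In the complex case we put
$R_\sigma=\max\{1,\log H_\sigma\}$. Then \eqref{eq:weight} holds for
$f\in\mathcal T$, and so for $f$ integral over $\mathcal T$. Since $\Delta_i$
divides $\Theta$ in $\mathcal T$, the lower bound on $|\sigma(\Theta)|$ gives
\begin{equation}\label{eq:Delta}
|\sigma(\Delta_i)|\ge e^{-CR_\sigma}.
\end{equation}
With \eqref{eq:integral}, this proves \eqref{eq:weight} on all of $\mathcal R$.

By \eqref{eq:Delta}, limit representations are non-degenerate. If $\F$ is
non-archimedean, then $R_{\sigma_n}=\log H_{\sigma_n}$ along $\mathcal U$. So
some trace has absolute value $e$ in $\F$, and one of the representations is
unbounded. Neither is standard. If $\F=\C$, the image of $\Theta$ is a limit of
points outside $D$. By the two properties above, the representations are not
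both bounded and not both standard. This proves (2).
\end{proof}

The next lemma turns approximate relations into exact ones. It is deduced from
the arithmetic Nullstellensatz in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:null}
Let $\omega\in\C^n$ generate a field of transcendence degree $m$. There is
$A_0>0$ with the following property. Let $d\ge2$, and consider any family of
polynomials $f\in\Z[z_1,\dots,z_n]$ of degree at most $d$, with coefficients at
most $e^d$ in absolute value and with $|f(\omega)|\le e^{-A_0d^{m+1}}$. Then
some homomorphism $\Z[\omega]\to\overline\Q$ sends all the numbers $f(\omega)$
to zero.
\end{lemma}

\section{Approximate relations: proof of the closing lemma}

We now prove Theorem~\ref{thm:count}. We may assume that $\mathcal S$ has at
least two elements. For $\gamma\in\mathcal S$ we have $|\gamma_2|\le s+O(1)$,
and if $s$ is large then $\gamma_1$ determines $\gamma_2$.

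\subsection{Exact relations}
Write $\mathcal R'=\Z[\omega]$, where the coordinates of $\omega$ include the
entries of finite generating sets of the groups $T_i\Gamma_iT_i^{-1}$. If both
lattices are arithmetic, take $\mathcal R'=\mathcal R$. For these conjugated
groups, consider the linear system
\begin{equation}\label{eq:system}
B^\gamma=B^{\gamma'}\qquad(\gamma,\gamma'\in\mathcal S)
\end{equation}
in the four entries of $B$. The lattices are cocompact, so the elements of
$\mathcal S$ have word length $O(s)$. Hence the $4\times4$ minors of the system
are integer polynomials in $\omega$, of degree $O(s)$ and with coefficients
$e^{O(s)}$. The matrix $T_1qT_2^{-1}$ has norm $\asymp1$ and solves the system
up to $O(e^{-As^{m+1}})$. By Cramer's rule, the minors are at most
$e^{O(s)-As^{m+1}}$.

Fix $A\ge10$ so large that Lemma~\ref{lem:null} applies. Then some homomorphism
$\mathcal R'\to\overline\Q$ annihilates all the minors.

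Suppose that both lattices are arithmetic, so that by assumption they are not
commensurable. Here $m=0$, so the minors themselves vanish. Undoing the
conjugation, we find a real matrix $B\ne0$ with
$\gamma_1\gamma_1'^{-1}B=B\gamma_2\gamma_2'^{-1}$ for all
$\gamma,\gamma'\in\mathcal S$. Let $\Lambda$ be generated by the elements
$\gamma_1\gamma_1'^{-1}$. If $\Lambda$ is elementary, it has $O(s)$ elements
with $|\cdot|\le2s$, and the theorem follows.

Otherwise $\Lambda$ fixes no line, so $B$ is invertible and
$\Lambda\subset\Gamma_1\cap B\Gamma_2B^{-1}$. A non-elementary subgroup of an
arithmetic Fuchsian group has the same invariant trace field as the group.
Indeed, a non-trivial embedding of the larger field that fixed the smaller one
would make the traces of the subgroup bounded. So it also has the same
invariant quaternion algebra. Thus $\Gamma_1$ and $B\Gamma_2B^{-1}$ have the
same such algebra inside $M_2(\R)$, and they intersect in a lattice
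\cite[Chapter~8]{MR}. The algebra contains elements of negative determinant,
and they commensurate $\Gamma_1$, so we may assume that $\det B>0$. This
contradicts $\mathcal C=\emptyset$.

From now on the lattices are not both arithmetic. By
Proposition~\ref{prop:places}(1) there is $\sigma\in\mathfrak S$ for which
\eqref{eq:system} has a non-zero solution. So there are non-zero matrices
$B,B'$ such that, for the representations $\rho_i^\sigma$,
\begin{equation}\label{eq:exact}
B^\gamma=B'\qquad\text{for all }\gamma\in\mathcal S .
\end{equation}

Suppose that the theorem fails with our value of $A$. Then there are
$s_n\to\infty$ and sets $\mathcal S_n$ as in the theorem with
\begin{equation}\label{eq:big}
\#\mathcal S_n>e^{(1-1/n)s_n}.
\end{equation}
Let $\sigma_n$ be the corresponding specializations, with weights $R_n$, and
fix an ultrafilter $\mathcal U$.

\subsection{A contraction inequality}
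For the representations $\rho_i^{\sigma_n}$ put $\ell_B=R_n^{-1}\log N_B$. By
\eqref{eq:weight} and cocompactness, for $h_1,h_2\in G$ we have
\begin{equation}\label{eq:coarse}
|\ell_B(g_1h_1,g_2h_2)-\ell_B(g_1,g_2)|\ll1+|h_1|+|h_2|,
\end{equation}
uniformly in $n$, $B$ and $g$.

\begin{lemma}\label{lem:contract}
There are $\vartheta,C>0$ and $c\in(0,1)$ such that, for $\mathcal U$-almost
every $n$, the functions $\Phi_B=e^{-\vartheta\ell_B}\delta^{-1/4}$ satisfy
\[
\int_{|h|\le s}\Phi_B(gh)\,dh\le Ce^{(1-c)s}\,\Phi_B(g)
\]
for all $B\ne0$, all $s\ge0$ and all $g$ with $\delta(g)>0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:places}(2), Proposition~\ref{prop:growth} applies to
the limit representations. Let $2\lambda$ be the exponent it provides. Fix
$\epsilon,\delta_1>0$ and a large $r$. We claim that, for $\mathcal U$-almost
every $n$, all $B\neq0$ and all $g$ with $\delta(g)\ge\delta_1$,
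\begin{equation}\label{eq:transfer}
\Leb\{y\in[-1,1]:\ell_B(gu_ya_r)-\ell_B(g)<\lambda r\}\le\epsilon .
\end{equation}
If not, choose counterexamples $(g_n,B_n)$. By \eqref{eq:equiv} we may assume
that $g_n\in\mathcal F_1\times\mathcal F_2$ and $\|B_n\|=1$. The $B_n$ define a
matrix $B_\infty$ of norm $1$ over $\F$. Only finitely many
$\gamma\in\Gamma_1\times\Gamma_2$ occur as the pair of integer parts $[\,\cdot\,]$
of $g_nu_ya_r$. For each of them,
$R_n^{-1}\log\|B_n^\gamma\|\to\log\|B_\infty^\gamma\|$ along $\mathcal U$. So
for suitable $n$ the pair $(g_n,B_\infty)$ contradicts
Proposition~\ref{prop:growth}. This proves the claim.

Take $\vartheta=D/r$, where $D$ is a large constant, and put
\[
J=\frac12\int_{-1}^1e^{-4\vartheta(\ell_B(gu_ya_r)-\ell_B(g))}\,dy .
\]
H\"older's inequality and Lemma~\ref{lem:delta} give
\[
\frac{I_r\Phi_B(g)}{\Phi_B(g)}\le
J^{1/4}\,\delta(g)^{1/4}\bigl(I_r(\delta^{-1/3})(g)\bigr)^{3/4}
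\le C_1J^{1/4}\bigl(e^{-3r/16}+\delta(g)^{1/4}\bigr).
\]
By \eqref{eq:coarse} we always have $J\le e^{C_2D}$. If $\delta(g)\ge\delta_1$,
then \eqref{eq:transfer} gives $J\le e^{-4\lambda D}+\epsilon e^{C_2D}$. The
constants $C_1,C_2,\lambda$ do not depend on $D,\epsilon,\delta_1,r$. Choose
first $D$ large, then $\epsilon$ and $\delta_1$ small, and then $r$ large.
Whether $\delta(g)\ge\delta_1$ or not, we obtain $I_r\Phi_B\le\frac14\Phi_B$.

Now \eqref{eq:submult} gives $I_{(j+1)r}\Phi_B\le\frac12I_{jr}\Phi_B$. The
function $\Phi_B$ changes by a bounded factor under bounded diagonal
translations. Hence $I_t\Phi_B\ll e^{-ct}\Phi_B$ for all $t\ge0$, with some
$c\in(0,1)$.

Finally, the disc of radius $s$ about $i$ is covered by the region
$\{y+ie^{-t}:|y|\le1,\ 0\le t\le s\}$ and its image under $z\mapsto-1/z$. The
area element is $e^t\,dy\,dt$. Integrating the last inequality over both
regions proves the lemma.
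\end{proof}

\subsection{End of the proof}
Take a large $n$ for which Lemma~\ref{lem:contract} holds, and drop it from the
notation. Put $g=(1,q^{-1})$ and $g'=(1,q'^{-1})$. For $\gamma\in\mathcal S$,
the definition of $\mathcal S$ gives $w$ with $|w|\ll e^{-10s}$ and
\[
g\gamma_1=\gamma\,g'[w],\qquad
\gamma^{-1}g=(g'\gamma_1^{-1})[\Ad(\gamma_1)w].
\]
Here $\gamma_1$ acts diagonally on the right. We have $\delta(g)\gg e^{-s}$,
and so $\delta(g\gamma_1)\gg e^{-2s}$. The displacements $w$ and
$\Ad(\gamma_1)w$ are much smaller than these numbers. They therefore change
$\delta$ by a bounded factor, and by \eqref{eq:coarse} they change $\ell_{B'}$
by a bounded amount. Using \eqref{eq:equiv} and \eqref{eq:exact}, we get
\[
\Phi_B(g\gamma_1)\asymp\Phi_{B'}(g'),\qquad
\Phi_{B'}(g'\gamma_1^{-1})\asymp\Phi_B(g).
\]

Sum both relations over $\gamma\in\mathcal S$. The elements $\gamma_1$ are
distinct and $\Gamma_1$ is discrete, so the sums are dominated by integrals
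over $|h|\le s+1$. Lemma~\ref{lem:contract} yields
\[
\#\mathcal S\cdot\Phi_{B'}(g')\ll e^{(1-c)s}\Phi_B(g),\qquad
\#\mathcal S\cdot\Phi_B(g)\ll e^{(1-c)s}\Phi_{B'}(g').
\]
Multiplying these inequalities gives $\#\mathcal S\ll e^{(1-c)s}$, with
constants independent of $n$. This contradicts \eqref{eq:big}, and
Theorem~\ref{thm:count} is proved. \qed

\section{A result on the Ehrenpreis conjecture}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
For (1), let $q\notin\mathcal C$. Multiplying $q$ on the left by $\Gamma_1$
conjugates the intersection, so we may assume that $q$ lies in a fixed compact
set. The set $\mathcal C$ is closed. So Theorem~\ref{thm:count}, with $q'=q$,
applies for all large $s$, and it bounds the critical exponent by $1-c_0$.

For (2), write $S_i=\Gamma_i\backslash\HH$ with $-1\in\Gamma_i$. Lift the
bi-Lipschitz map to a homeomorphism $\phi$ of $\HH$. It conjugates a subgroup
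$\Lambda<\Gamma_2$ of index at most $Q$ into $\Gamma_1$, up to sign. Composing
with an element of $\Gamma_1$, we may assume that $\phi(i)$ lies in a fixed
compact set. Let $s=C_1\log Q$, and suppose that $\epsilon<\exp(-C_2s^{m+1})$,
where $C_1$ and then $C_2$ are large.

Choose an isometry $q$ that agrees with $\phi$ up to $O(\epsilon)$ at the
vertices of a fixed triangle. In the hyperboloid model, a point is a linear
function of the hyperbolic cosines of its distances to these vertices. Hence
$\phi$ and $q$ agree up to $\epsilon e^{O(s)}$ on the disc of radius $3s$ about
$i$. Replacing $\Gamma_2$ by its mirror image if necessary, we may assume that
$q\in G$. The set $\mathcal C$ is empty in either case. For each
$\lambda\in\Lambda$ with $|\lambda|\le2s$ we thus have $\lambda'\in\Gamma_1$
with $\lambda'^{-1}q\lambda=q+O(\epsilon e^{O(s)})$.

Some coset of $\Lambda$ contains $\gg e^s/Q$ elements of $\Gamma_2$ with
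$|\cdot|\le s$. Write them as $\lambda\gamma_0$, where $\gamma_0$ is one of
them. Choose $\gamma_0'\in\Gamma_1$ such that $q'=\gamma_0'^{-1}q\gamma_0$ lies
in a fixed compact set. The pairs $(\lambda'\gamma_0',\lambda\gamma_0)$ belong
to the set $\mathcal S$ of Theorem~\ref{thm:count}, with $s+O(1)$ in place of
$s$. So $e^s/Q\ll e^{(1-c_0)s}$, which is false for large $C_1$.
\end{proof}

\appendix

\section{}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:delta}]
We may assume that $\Y\ne\emptyset$. Let $c>0$ be small. If
$\delta(x)\le ce^{-r}$, write $x=z[w]$ with $z\in\Y$. Then
$\delta(xu_ya_r)\gg e^r|P_w(y)|$ for $|y|\le1$, and \eqref{eq:sublevel} gives
$\int_{-1}^1|P_w|^{-1/3}\ll|w|^{-1/3}$. If $\delta(x)>ce^{-r}$, then
$\delta(xu_ya_r)\gg e^{-2r}$. In both cases
\[
I_r(\delta^{-1/3})\le Ce^{-r/3}\delta^{-1/3}+Ce^{2r/3}.
\]
Fix $r$ with $2Ce^{-r/3}\le e^{-r/4}$. By \eqref{eq:submult},
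\[
I_{(j+1)r}(\delta^{-1/3})\le e^{-r/4}I_{jr}(\delta^{-1/3})+O(1).
\]
Iteration proves the lemma at multiples of $r$. The general case follows
because $\delta$ changes by a bounded factor under bounded translations.
\end{proof}

\section{}\label{app:B}

\begin{proof}[Proof of Lemma~\ref{lem:null}]
Let $V$ be the Zariski closure of $\omega$ over $\Q$. It has pure dimension
$m$, and its algebraic points are the homomorphisms $\Z[\omega]\to\overline\Q$.
We use the following consequence of the theorem of D'Andrea, Krick and Sombra
\cite[Theorem~1]{DKS}. Suppose that at most $m+1$ integer polynomials $F_j$, of
degree and logarithmic height $O(d)$, have no common zero on $V$. Then there is
an identity $N=\sum_jG_jF_j$ on $V$, where $N$ is a non-zero integer and the
$G_j$ are integer polynomials of degree and logarithmic height $O(d^{m+1})$.
Evaluating at $\omega$ gives
\begin{equation}\label{eq:DKS}
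\max_j|F_j(\omega)|\ge e^{-O(d^{m+1})}.
\end{equation}

Suppose that the given polynomials have no common zero on $V$. We construct the
$F_j$ inductively. Assume that $F_1,\dots,F_j$ cut out a non-empty subset of
$V$ of dimension at most $m-j$. By B\'ezout's theorem it has at most
$K=O(d^j)$ irreducible components. On each component choose a point, and a
polynomial of the family that does not vanish there. Some linear combination of
these polynomials, with integer coefficients in $[0,K]$, vanishes at none of
the points. Indeed, the product of its values at the points is a non-zero
polynomial of degree at most $K$ in the coefficients. Let $F_{j+1}$ be this
combination.

After at most $m+1$ steps no common zero is left. The $F_j$ have degree and
logarithmic height $O(d)$, and $|F_j(\omega)|\le d^{O(1)}e^{-A_0d^{m+1}}$. For
large $A_0$ this contradicts \eqref{eq:DKS}.
\end{proof}

\end{document}
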